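\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,hyperref,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ch}{\mathrm{char}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\red}{\mathrm{red}}
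\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RG}{R\Gamma}
\newcommand{\sslash}{/\!\!/}

\begin{document}
\title{\textsc{Heegner Point Main Conjecture at Eisenstein Primes for Ring Class Characters}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Perrin-Riou's Heegner point main conjecture, integrally, for a weight two newform at every Eisenstein prime $p$ of good reduction and for its twist by every ring class character of conductor prime to the level. The prime may be $2$, and it may be split, inert or ramified in the imaginary quadratic field. For a general character the identity contains an explicit Tamagawa factor. We deduce the equivariant main conjecture over the ring class tower of $p$-power conductor, and a converse of the Gross-Zagier-Kolyvagin theorem for these twists.
\end{abstract}

\section{Introduction}
Let $p$ be any prime. Let $f=\sum a_n\bq^n$ be a newform of weight two on $\Gamma_0(N)$ with $p\nmid N$. Fix embeddings of $\bar\Q$ into $\C$ and $\bar\Q_p$. Let $L/\Q_p$ be a finite extension, which we enlarge freely, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$. A bar on a representation or a character denotes reduction modulo $\varpi$. Let $V$ be the representation of $G_\Q$ over $L$ on which the arithmetic Frobenius $\Fr_\ell$ has trace $a_\ell$ and determinant $\ell$, and let $T\subset V$ be any stable lattice. Let $K$ be an imaginary quadratic field of discriminant $D_K$. Let $\chi$ be a ring class character of $K$ of conductor $cp^s$, where $p\nmid c$. Our only assumptions are:
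\begin{itemize}
\item[(1)] $\bar T$ is reducible (over a large enough $\F$);
\item[(2)] every prime dividing $N$ splits in $K$, and $c$ is prime to $N$.
\end{itemize}
Assumption (1) forces $a_p$ to be a unit \cite[Theorem 2.6]{Edix}. Let $\alpha$ be the unit root of $x^2-a_px+p$. There is a $G_{\Q_p}$-stable line $T^+\subset T$ such that $T^-=T/T^+$ is free and unramified, with Frobenius eigenvalue $\alpha$.

Write $K[m]$ for the ring class field of conductor $m$ and $K_\infty$ for the anticyclotomic $\Z_p$-extension. Put $\Gamma=\Gal(K_\infty/K)$, $\Lambda=\cO[[\Gamma]]$ and $\Omega=\Lambda/\varpi$. Let $\theta:G_K\to\Lambda^\times$ be the product of $\chi$ and the tautological character. Put $\bT=T\otimes\Lambda(\theta^{-1})$ and $\mathbf A=\Hom_{\rm cts}(\bT,\mu_{p^\infty})$, and define $\bT^\pm$ likewise.\\

\noindent\underline{Selmer Conditions}:\\
On $\bT$ we take the condition $\mathcal F$ given by the image of $H^1(K_w,\bT^+)$ if $w\mid p$, and by all of $H^1(K_w,\bT)$ if $w\nmid p$. On $\mathbf A$ we take the orthogonal complements. Put
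$$S=H^1_{\mathcal F}(K,\bT),\qquad X=\Hom(H^1_{\mathcal F}(K,\mathbf A),\Q_p/\Z_p).$$
If $T$ is the Tate module of an elliptic curve and $\chi=1$, these are the usual compact and dual Selmer groups over $K_\infty$ \cite[\S2]{Greenberg}.

\subsection{Perrin-Riou's Conjecture}
Let $\pi:T_pJ_0(N)\to T$ be a non-zero Galois equivariant map. By Tate's theorem it comes from a map of $p$-divisible groups over $\Z_p$. The Lie algebra of the target is free of rank one over $\cO$, so the tangent map of $\pi$ is a cusp form $c_\pi f$, with $c_\pi\in\cO$ well defined up to a unit. For a modular parameterization of an elliptic curve, $c_\pi$ is the Manin constant.

Let $\pi(x_m)\in H^1(K[m],T)$ be the Kummer class of the Heegner point of conductor $m$. The classes $\alpha^{-k}(\pi(x_{cp^k})-\alpha^{-1}\pi(x_{cp^{k-1}}))$ are norm compatible, and their $\theta$-component is the Heegner class $\kappa\in S$ (see Section \ref{heeg}). For an inert prime $q\mid c$ let $\ft_q\subset\cO$ be the ideal generated by $a_q$ and the elements $\chi(\sigma)-1$, with $\sigma$ in the inertia group at $q$. Put $\ft_\chi=\prod_q\ft_q$.

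\begin{theorem}\label{main}
Under assumptions (1) and (2), the $\Lambda$-modules $S$ and $X$ have rank one, and
$$c_\pi^2\,\ft_\chi^2\cdot\ch_\Lambda(X_{\rm tors})=\ch_\Lambda(S/\Lambda\kappa)^2$$
as ideals of $\Lambda$.
\end{theorem}

The case $\chi=1$ is the conjecture of \cite{PR}, which was stated there for odd $p$. For elliptic curves it reads as follows.

\begin{corollary}
Let $E/\Q$ be an elliptic curve of conductor $N$ with good reduction at $p$. Suppose that $E$ has a rational $p$-isogeny, or that $p=2$ and $G_\Q\to\mathrm{Aut}(E[2])$ is not surjective. Then $c_\pi^2\,\ch(X_{\rm tors})=\ch(S/\Lambda\kappa)^2$ for every imaginary quadratic field in which the primes dividing $N$ split.
\end{corollary}

\begin{remark}
The ideal $\ft_q^2$ is the Tamagawa factor of $T(\chi^{-1})$ at $q$. It appears because $q$ splits completely in $K_\infty$. We have $\ft_\chi=\cO$ if $c$ has no inert prime factor, or if $\chi$ has order prime to $p$. With our normalization of $\kappa$ no factor $\#\cO_K^\times$ is needed.
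\end{remark}

For $\chi=1$ and large Galois image, Howard \cite{Howard} proved one divisibility and Wan \cite{Wan} proved the first cases of the equality. Wan assumes that $p\geq5$ is split, that $N$ is square free and that some prime factor of $N$ is not split. Further cases with irreducible $\bar T$ are treated in \cite{BCK,Sweeting,BLV,BCS,YZ}. Lei and Neamti \cite{LN} prove one divisibility for any splitting of $p$, under residual hypotheses. Eisenstein primes were treated by Castella, Grossi, Lee and Skinner \cite{CGLS,CGS} and by Keller and Yin \cite{KY}. Their equalities pass through the $p$-adic $L$-function of Bertolini-Darmon-Prasanna, and they take $p$ odd and split in $K$. The point of Theorem \ref{main} is that it is an exact identity for arbitrary twists, and that it includes the primes dividing $2D_K$. We prove no equality when $\bar T$ is absolutely irreducible or when $p\mid N$.

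As in \cite{GV,CGLS}, we combine one divisibility with a computation modulo $\varpi$. We use no $p$-adic $L$-function. Instead we show that the Heegner class itself is congruent to an elliptic unit. This idea goes back to the Eisenstein descents of Mazur \cite{Mazur} and Gross \cite{Gross84}; see \cite{LR} for a comparison in characteristic zero at split primes. The congruence is non-trivial by the method of Cornut and Vatsal \cite{Cornut,CV}, and our choice of lattice follows an argument of Vatsal \cite{Vatsal}. When $\ft_\chi\neq\cO$ the class $\kappa$ vanishes modulo $\varpi$. In that case we divide it by $\ft_\chi$ and identify the reduction with a combination of Kolyvagin derivatives.

\subsection{Equivariant Main Conjecture}
Let $R=\cO[[\Gal(K[p^\infty]/K)]]$. This ring need not be regular. Let $C_R$ be the Selmer complex of $T\otimes R$ with the ordinary condition at $p$ and the unramified condition elsewhere. Let $\by\in H^1(C_R)$ be the class of the above norm compatible system for $c=1$. Over the total ring of fractions of $R$, duality identifies $\det^{-1}C_R$ with the tensor square of $H^1(C_R)$.

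\begin{theorem}\label{equiv}
Under assumptions (1) and (2), the element $c_\pi^{-2}\,\by\otimes\by$ is an $R$-basis of $\det_R^{-1}C_R$.
\end{theorem}

Equivariant conjectures of this kind are studied by Castella and Sano \cite{CS}, who prove cases in which $p$ is split. We do not treat the equivariant statement with a tame conductor.

\subsection{Converse of Gross-Zagier-Kolyvagin Theorem}
\begin{theorem}\label{conv}
Assume (1) and (2). If the Bloch-Kato Selmer group $H^1_f(K,V(\chi^{-1}))$ has dimension one, then $L(f/K,\chi,s)$ has a simple zero at $s=1$.
\end{theorem}

\section{Known Results}
\subsection{Heegner Points}\label{heeg}
Fix $\fN$ with $\cO_K/\fN\simeq\Z/N$. For $m$ prime to $N$ let $\cO_m$ be the order of conductor $m$, and put
$$x_m=(\C/\cO_m,\ (\fN\cap\cO_m)^{-1}/\cO_m)\in X_0(N)(K[m]).$$
Using $\fN^2$ we get a point of $X_0(N^2)$, also written $x_m$. Let $B_d$ be the degeneracy map $z\mapsto dz$. For $q\mid N$ we have $B_q(x_m)=\Fr_w(x_m)$, where $w$ is the prime above $q$ that divides $\fN$. For $m>1$ and $\ell\nmid N$,
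\begin{equation}\label{norm}
\Tr_{K[m\ell]/K[m]}\,x_{m\ell}=\begin{cases}T_\ell x_m-x_{m/\ell}&\ell\mid m,\\ T_\ell x_m&\ell\nmid m\text{ inert},\\ (T_\ell-\Fr_w-\Fr_{\bar w})x_m&\ell=w\bar w\nmid m\text{ split}.\end{cases}
\end{equation}
In the second case $x_{m\ell}\equiv\Fr_\ell(x_m)$ modulo every prime above $\ell$. See \cite{Gross84,PR,Gross91}.

For $m$ prime to $Np$ put $R_m=\cO[[\Gal(K[mp^\infty]/K)]]$, with $G_K$ acting through the inverse of the tautological character. Let $Y$ be $X_0(N)$ or $X_0(N^2)$, possibly with the cusps other than $\infty$ removed. Let $Z$ be a $G_\Q$-module finitely generated over $\cO$. A \emph{class on $Y$} will mean an element $\xi\in H^1(Y_\Q,Z)$ with $\xi(\infty)=0$, or equivalently an element of $H^1(Y_{\bar\Q},Z)^{G_\Q}$. If $Y$ is complete with Jacobian $J$, this is an equivariant map $T_pJ\to Z$, and $\xi(x)$ is the image of the Kummer class of $x-\infty$. If $T_p\xi=(a+p/a)\xi$ for a unit $a$, then (\ref{norm}) gives
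$$\by_m(\xi)=\varprojlim_k\ a^{-k}\bigl(\xi(x_{mp^k})-a^{-1}\xi(x_{mp^{k-1}})\bigr)\in H^1(K,Z\otimes R_m).$$
The class $\kappa$ is the image of $\by_c(\pi)$ under $\theta:R_c\to\Lambda$.

At a prime above $p$, a Kummer class becomes unramified in the \'etale quotient of $T_pJ$. Unramified classes have no universal norms in an infinitely ramified tower. So $\by_m(\pi)$ has zero image in $H^1(K_w,T^-\otimes R_m)$ for $w\mid p$, and $\kappa\in S$.

\subsection{Results of Cornut-Vatsal and Ihara}
Let $\tilde X$ be the modular curve over $\Q$ attached to an open subgroup of $\mathrm{GL}_2(\hat\Z)$ that contains the scalars and has level $M$ prime to $p$. Let $\ell\nmid Mp$ be inert in $K$, and write $\red$ for reduction at a fixed place above $\ell$. The geometric components and the supersingular points of $\tilde X$ modulo $\ell$ are defined over $\F_{\ell^2}$.

\begin{theorem}[{\cite[Corollary 2.10]{CV}}]\label{CV}
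Let $\tilde x_k$ be points of $\tilde X$ with CM by $K$, in one $p$-isogeny class and with conductors tending to infinity. Let $G\subset\Gal(K^{ab}/K)$ be an open subgroup. Let $\mathcal R\subset\Gal(K^{ab}/K)$ be a finite set whose elements are distinct modulo the ideles with $p$-component in $\Q_p^\times$. Then for large $k$ the following holds. Every tuple $(s_\sigma)_{\sigma\in\mathcal R}$ of supersingular points, with $s_\sigma$ on the component of $\red(\sigma\tilde x_k)$, equals $(\red(\sigma\gamma\tilde x_k))_\sigma$ for some $\gamma\in G$.
\end{theorem}

\begin{theorem}[\cite{Ihara}; see also {\cite[\S4]{Ribet}}]\label{Ihara}
(a) A finite \'etale cover of a component of $\tilde X_{\F_{\ell^2}}$ in which all supersingular points split completely becomes trivial over $X(M)_{\bar\F_\ell}$.

(b) Let $q\nmid M$ be prime and let $\eta$ be a homomorphism from $\Gamma_0(M)$ to a finite abelian group. If $\eta+B_q^*\eta=0$ on $\Gamma_0(Mq)$, then $\eta$ vanishes on a congruence subgroup.
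\end{theorem}

\subsection{Serre's Differential}\label{serre}
Let $Y$ be a complete modular curve of level prime to $p$, with Jacobian $J$. An element of $H^1(Y_{\bar\Q},\mu_p)=J[p]$ reduces modulo $p$ to a divisor class $D$ with $pD=\mathrm{div}(g)$. Sending it to $dg/g$, and fixing a generator of $\mu_p$, we get a linear map
$$\omega:H^1(Y_{\bar\Q},\bar\F_p)\longrightarrow H^0(Y_{\bar\F_p},\Omega^1).$$
It commutes with pull-back and with the Hecke operators, including $T_p$, and it is injective on $J(\bar\F_p)[p]\otimes\bar\F_p$ (see \cite{Serre} and \cite[\S6]{Wiles}). By Cartier duality, $\omega(\xi)=0$ if and only if the homomorphism $\xi:J[p]\to\bar\F_p$ kills the multiplicative part of $J[p]$.

\subsection{Main Conjecture for Elliptic Units}
Let ${}_\fa\Theta_A$ be Kato's function with divisor $\mathrm N\fa\,(0)-A[\fa]$ on an elliptic curve $A$. It is compatible with norms for isogenies of degree prime to $\fa$ \cite[1.3, 15.4]{Kato}. For an ideal $\ff$ of $\cO_K$ and $\fa$ prime to $6p\ff$, the values ${}_\fa\Theta_{\C/\ff p^k}(1)$ form a norm compatible system ${}_\fa z_\ff$ in the ray class tower $K(\ff p^\infty)$. For a prime $w$, the norm of ${}_\fa z_{\ff w}$ is ${}_\fa z_\ff$ if $w\mid\ff p$, and is $(1-\Fr_w^{-1})\,{}_\fa z_\ff$ otherwise.

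Let $\Lambda_K$ be the Iwasawa algebra over $\cO$ of the $\Z_p^2$-extension of $K$. Let $\vartheta:\Gal(K(\ff p^\infty)/K)\to\Lambda_K^\times$ be the tautological character times a character of finite order. Put
$$B_K=\RG(\cO_K[1/\ff p],\Lambda_K(1)(\vartheta^{-1})).$$
The Kummer map gives a map $\pr$ from norm compatible systems to $H^1(B_K)$, with $\pr(\sigma v)=\vartheta(\sigma)\pr(v)$. The element $z_\ff=(\mathrm N\fa-\vartheta(\sigma_\fa))^{-1}\pr({}_\fa z_\ff)$ is independent of $\fa$, where $\sigma_\fa$ is the Artin symbol. The following theorem of Johnson-Leung and Kings extends Rubin's work to every prime $p$.

\begin{theorem}[{\cite[Theorem 5.2]{JLK}}]\label{JLK}
$H^1(B_K)$ has rank one, $H^2(B_K)$ is torsion, and $z_\ff$ is a basis of $\det^{-1}_{\Lambda_K}B_K$.
\end{theorem}

It makes no difference whether $\ff$ is the conductor of $\vartheta$. Indeed, a new prime $w$ multiplies both $z_\ff$ and the characteristic ideal of $H^2$ by $1-\vartheta(\Fr_w)^{-1}$.

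\section{Proof of the Main Results}
\subsection{Duality and Selmer Complexes}\label{cx}
Let $A$ be a reduced noetherian ring. We call a perfect complex $B$ over $A$ \emph{torsion} if it is acyclic at the minimal primes. It then has an invertible fractional ideal $\ch(B)$, which is multiplicative in triangles. For regular $A$ this is $\prod_i\ch(H^i(B))^{(-1)^i}$. If $B$ is acyclic at a prime $\mathfrak q$, then a generator of $\ch(B)$ is a unit at $\mathfrak q$ and specializes to a generator of $\ch(B\otimes A/\mathfrak q)$ \cite[Theorem 3]{KM}. Tensor products of complexes are derived.

For $x\in H^1(B)$ write $B/x$ for the cone of $x:A[-1]\to B$. Given a pairing $B\to R\Hom(B,A)[-3]$, the class $x$ also defines a map $B/x\to A[-2]$, and we write $B\sslash x$ for its fibre. Replacing $x$ by $ax$ divides $\ch(B/x)$ by $a$ and $\ch(B\sslash x)$ by $a^2$. This lets us allow classes $x$ with denominators.

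Let $C$ be the Selmer complex \cite{Nek} of $\bT$ with the local conditions $\RG(K_w,\bT^+)$ for $w\mid p$ and $\tau_{\leq1}\RG(K_w,\bT)$ for $w\mid Nc$. We describe the latter.

Suppose $q=w\bar w$ is split. Then $\Fr_w$ has infinite order in $\Gamma$. So the condition is the unramified one, given by $\Fr_w-1$ acting on $\bT^{I_w}$, and
\begin{equation}\label{euler}
\ch\,H^1(K_w,\bT)=\ch\,H^2(K_{\bar w},\bT)=(P_w).
\end{equation}
Here $P_w=1-a_qq^{-1}\theta(\Fr_w)$ if $q\mid N$, and $P_w=1$ if $q\mid c$.

Write $c=c_0c_1c_2$, where $c_0$ collects the primes at which $\bar\chi$ is ramified. The local cohomology vanishes at these primes, and $c_0$ is the prime-to-$p$ conductor of $\bar\chi$. Any other prime $q\mid c$ divides $c$ once, and is either inert with $p\mid q+1$ or split with $p\mid q-1$. These primes make up $c_1$ and $c_2$ respectively.

For an inert prime $\ell\nmid Np$, let $\sigma_\ell$ generate tame inertia, and let $F_\ell\in G_{K_\ell}$ be a Frobenius element that is trivial on all ring class fields. On $T$ we have $F_\ell=\Fr_\ell^2$ and
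\begin{equation}\label{CH}
F_\ell-1=a_\ell\Fr_\ell-(\ell+1).
\end{equation}
For a cocycle $y$ put $\fin_\ell(y)=y(F_\ell)$ and $\sing_\ell(y)=y(\sigma_\ell)$.

Let $q\mid c_1$, and let $\sigma_q$ act on $T(\chi^{-1})$ by $\zeta_q\in\mu_{p^\infty}$. Choose a generator $t_q$ of $\ft_q$ and put
\begin{equation}\label{rho}
\rho_q=(1-\zeta_q)/t_q,\qquad\rho_q'=a_q/t_q,\qquad A_q=(F_q-1)/t_q.
\end{equation}
Since $\zeta_q-1$ divides $q+1$, (\ref{CH}) shows that $A_q\in\mathrm{End}(T)$, and that $A_q$ is invertible unless $\rho_q$ is a unit. The cocycle relation is $(\zeta_q-1)\fin_q=(F_q-1)\sing_q$. Hence the local cocycles with values in $T(\chi^{-1})$ form the module
$$\mathcal L_q=\{(\fin_q,\sing_q)=(A_qb,-\rho_qb):b\in T\}.$$
The local condition is $[T\to\mathcal L_q]\otimes\Lambda$. The local $H^1$ and $H^2$ of $\bT$ both have characteristic ideal $\ft_q^2$.

The lattice $T$ has a perfect alternating pairing with values in $\cO(1)$, and complex conjugation $\tau$ inverts $\theta$. So global duality \cite[6.3]{Nek} gives a $\Lambda$-linear pairing $C\to R\Hom(C,\Lambda)[-3]$. Its cone comes from the split primes and has finite cohomology. We have $H^1(C)=S$. Also $H^2(C)$ is pseudo-isomorphic to $X$, because $H^2(K_w,\bT^+)$ is finite for $w\mid p$. At each height one prime, $C$ is represented by two free modules in degrees $1$ and $2$. Therefore Theorem \ref{main} says that $C\sslash\kappa$ is torsion and that
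$$\Delta:=c_\pi^{-2}\ft_\chi^{-2}\,\ch(C\sslash\kappa)^{-1}=c_\pi^{-2}\ft_\chi^{-2}\,\ch(S/\Lambda\kappa)^2\,\ch(X_{\rm tors})^{-1}$$
is the unit ideal. Scaling $\pi$ does not change $\Delta$, so from now on we allow $\pi$ to take values in $V$.

\begin{lemma}\label{lattice}
$\Delta$ does not depend on $T$. Neither does $c_\pi^2\,\ch(C_R\sslash\by)$.
\end{lemma}
\begin{proof}
By (1) it is enough to treat $T\subset T'$ with $T'/T$ of length one. Let $e\in\{0,1\}$ be the length of $T'^+/T^+$. Passing to $T'$ multiplies $c_\pi$ by $\varpi^e$ and the pairing by $\varpi$. By the global and local Euler characteristic formulas, the cone of the map of Selmer complexes contributes $\varpi^{-1+2(1-e)}$. The primes away from $p$ contribute nothing, since $\ft_q$ does not depend on $T$. So $\ch(C\sslash\kappa)$ is multiplied by $\varpi^{-2e}$. Over $R$ the cone is a perfect complex of $R/\varpi$-modules with the same Euler characteristic, and the same computation applies.
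\end{proof}

The next lemma will be used twice. Let $D$ be a discrete valuation ring. Let $C_0,C_1$ be self-dual Selmer complexes over $D$ that differ at one prime. Suppose that the local $H^1$ there is the direct sum of two Lagrangians $L_0,L_1$, free of rank two, and that the condition defining $C_i$ consists of the local $H^0$ together with $L_i$.

\begin{lemma}\label{switch}
Let $x_i\in H^1(C_i)$ have non-zero localizations $l_i\in L_i$, divisible by exactly the same power of the uniformizer. If $C_0\sslash x_0$ is torsion then so is $C_1\sslash x_1$, and $\ch(C_0\sslash x_0)=\ch(C_1\sslash x_1)$.
\end{lemma}
\begin{proof}
Let $C^+$ be the complex defined by $L_0\oplus L_1$, and let $E$ be the cone of $(x_0,x_1):D^2[-1]\to C^+$. There is a triangle $C_0/x_0\to E\to(L_1/Dl_1)[-1]$. Its boundary map, followed by the global pairing with $x_0$, is the local pairing with $l_0$. So we get a triangle
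$$C_0\sslash x_0\longrightarrow E\longrightarrow\bigl[L_1/Dl_1\xrightarrow{\langle\,\cdot\,,\,l_0\rangle}D\bigr].$$
The kernel and cokernel of the map in brackets have the same finite length. Thus $E$ is torsion if and only if $C_0\sslash x_0$ is, and they have the same characteristic ideal. Finally, $E$ is symmetric in the two indices.
\end{proof}

\subsection{Kolyvagin Derivatives}
Let $G$ be a finite subgroup of $\Gal(K[mp^\infty]/K)$. The ring $R_m$ is flat over $\cO[G]$. For a finitely generated $\cO[G]$-module $Z$, the module $T\otimes R_m\otimes_{\cO[G]}Z$ has no invariants under an inertia group at $p$, because that group has infinite image in $\Gamma$. Hence
\begin{equation}\label{left}
Z\longmapsto H^1(K,T\otimes R_m\otimes_{\cO[G]}Z)\quad\text{is left exact.}
\end{equation}
The same holds with a finite module in place of $T$, and locally at $p$ for $T^-$. This replaces the usual hypothesis that there is no rational $p$-torsion.

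Fix $m$ prime to $Np$ and a quotient $\bar\cO$ of $\cO$. Let $n$ be a square free product of inert primes $\ell\nmid mNp$ with $\ell+1=a_\ell=0$ in $\bar\cO$. The element $\sigma_\ell$ acts on $R_{mn}$ as multiplication by a group element of order $\ell+1$, which we also call $\sigma_\ell$. Put $\Tr_\ell=\sum_{i=0}^\ell\sigma_\ell^i$ and $D_\ell=\sum_{i=0}^\ell i\sigma_\ell^i$, so that $(\sigma_\ell-1)D_\ell=\ell+1-\Tr_\ell$. Restriction corresponds to $R_{mn/\ell}\simeq\Tr_\ell R_{mn}$. Let $\xi$ be a $T$-valued class on $X_0(N)$ or $X_0(N^2)$ with $T_\ell\xi=a_\ell\xi$ for all $\ell\nmid N$. For any $\rho_\ell,\rho'_\ell\in\cO$ put
$$\bd_n=\sum_{d\mid n}\ \prod_{\ell\mid d}\rho_\ell D_\ell\prod_{\ell\mid n/d}\rho'_\ell\cdot\by_{md}(\xi)\in H^1(K,T\otimes R_{mn}).$$
Over $\bar\cO$ this class is fixed by every $\sigma_\ell$. By (\ref{left}) it descends uniquely to $\bar\bd_n\in H^1(K,T\otimes R_m\otimes\bar\cO)$. The next lemma is Kolyvagin's relation.

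\begin{lemma}\label{koly}
Let $\ell\mid n$ and $v=\fin_\ell(\bar\bd_{n/\ell})$. Then
$$\sing_\ell(\bar\bd_n)=-\rho_\ell\Fr_\ell v,\qquad\fin_\ell(\bar\bd_n)=\bigl(\rho'_\ell+\tfrac{\ell(\ell+1)}2\rho_\ell\Fr_\ell\bigr)v,$$
where $\Fr_\ell$ acts on the factor $T$.
\end{lemma}
\begin{proof}
Write $\bd_n=\rho_\ell D_\ell\mathbf z+\rho'_\ell\bd_{n/\ell}$. By (\ref{norm}) we can choose cocycles $Z,Z'$ for $\mathbf z,\bd_{n/\ell}$ such that $Z$ projects to $a_\ell Z'$. Put $v'=Z'(F_\ell)$. For weight reasons every local class of $T$ over a finite extension of $K_\ell$ is unramified. So Shapiro's lemma and the congruence relation give $b\in T\otimes R_{mn}$ with
$$Z(F_\ell)=\Tr_\ell\Fr_\ell v'+(F_\ell-1)b,\qquad Z(\sigma_\ell)=(\sigma_\ell-1)b.$$
Let $b_0$ be the image of $b$ in $T\otimes R_{mn/\ell}$. Projecting the first identity gives
$$(F_\ell-1)b_0=(a_\ell-(\ell+1)\Fr_\ell)v'=-(F_\ell-1)\,\ell\,\Fr_\ell^{-1}v'.$$
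Since $F_\ell-1$ is injective, $b_0=-\ell\,\Fr_\ell^{-1}v'$. Over $\bar\cO$ we have $F_\ell=1$ and $b_0=\Fr_\ell v'$, and the cocycle $D_\ell Z$ takes values in $T\otimes\Tr_\ell R_{mn}$. Its values at $\sigma_\ell$ and $F_\ell$ are $-\Tr_\ell b_0$ and $\frac{\ell(\ell+1)}2\Tr_\ell\Fr_\ell v'$. The lemma follows.
\end{proof}

\subsection{The Euler System Divisibility}
The argument here is that of Kolyvagin and Howard \cite{Howard}, with the ultrafilter patching of Sweeting \cite{Sweeting}. We give it in full, since we need it without their hypotheses.

\begin{proposition}\label{ES}
If $C\sslash\kappa$ is torsion, then $\Delta\subset\Lambda[1/p]$.
\end{proposition}
\begin{proof}
Scale $\pi$ so that it is $T$-valued. Let $P\neq(\varpi)$ be a height one prime, $k$ its residue field, and $V_k=\bT\otimes k$. We must show that $\ch(C\sslash\kappa)^{-1}$ is integral at $P$.

\emph{Step 1: patching.} The level of an inert prime $\ell\nmid Ncp$ is the largest $i$ with $2p^i\mid\ell+1$ and $p^i\mid a_\ell$. Let $n$ be a product of distinct primes of level at least $i$. Let $C_i(n)$ be the Selmer complex of $\bT/p^i$ obtained from $C/p^i$ by taking, at each $\ell\mid n$, the local $H^0$ together with $\ker\fin_\ell$. This transverse subspace is a Lagrangian complement of the unramified one.

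Form $\bar\bd_n$ with $m=c$, $\xi=\pi$, $\rho_\ell=1$ and $\rho'_\ell=0$. Its image lifts to $H^1(C_i(n))$, for the following reason. The local conditions of Section \ref{cx} make sense for $T(\chi^{-1})\otimes R_n$ and are exact in the coefficient module. (The primes dividing $c_1$ split completely in $K[np^\infty]$.) Impose no condition at $n$. The images of the $\by_{cd}(\pi)$ lift uniquely to $H^1$ of the resulting Selmer complex, and (\ref{left}) holds for this complex. So the descent can be carried out there. Lemma \ref{koly} then gives $\fin_\ell=0$ for $\ell\mid n$.

Fix a non-principal ultrafilter $\mathcal U$ on $\mathbb N$. An \emph{ultraprime} is a sequence $\lambda=(\ell_j)$ of inert primes whose levels tend to infinity along $\mathcal U$. Let $n=(n_j)$ be a finite product of distinct ultraprimes, and let $i_j\to\infty$ be a lower bound for the levels. Let $\mathfrak m$ be the maximal ideal of $\Lambda$, and represent $C_{i_j}(n_j)\otimes\Lambda/\mathfrak m^{i_j}$ by a minimal free complex. The ranks are bounded in terms of the number of primes. Since $\Lambda$ is compact, the matrices of differentials, maps and homotopies converge along $\mathcal U$. We obtain perfect complexes $C(n)$ over $\Lambda$ and classes $\kappa_n\in H^1(C(n))$, with $C(1)=C$ and $\kappa_1=\kappa$. The localization triangles and the pairings pass to the limit. So $C(n)_P$ is self-dual, and $\sing_\lambda(\kappa_{n\lambda})=-\Fr_\lambda\fin_\lambda(\kappa_n)$.

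Put $H(n)=H^1(C(n)\otimes k)$. Suppose that $C(n)\sslash\kappa_n$ is torsion. Then $H^1(C(n))_P$ is free of rank one. Let $x\neq0$ be the image in $H(n)$ of a generator. If $\fin_\lambda(x)\neq0$, then by Lemma \ref{switch} the complex $C(n\lambda)\sslash\kappa_{n\lambda}$ is torsion and has the same characteristic ideal at $P$. If $\dim H(n)=1$, then $C(n)_P\simeq\Lambda_P[-1]\oplus\Lambda_P[-2]$, and $\ch(C(n)\sslash\kappa_n)^{-1}$ is integral at $P$. So it suffices to reach $\dim H(n)=1$ by such steps.

\emph{Step 2: the Galois image.} If $\eta\neq1$ is a quadratic character of conductor prime to $N$, then $f\otimes\eta$ has level larger than $N$. So $V\not\simeq V\otimes\eta$. This has three consequences. First, $V_k$ is absolutely irreducible over $K$. Second, $K_\infty\cap K(T)$ is finite over $K$. Otherwise the quadratic character of $K$ would occur in the Lie algebra of the image of $G_\Q$, hence in $\mathrm{End}(V)$. Third, $V_k$ is isomorphic to its conjugate by $\tau$ only if $\theta^2=1$ in $k$. Indeed, such an isomorphism forces $\theta^4=1$, and a quadratic ring class character extends to a quadratic character of $G_\Q$ unramified at $N$. When $\theta^2=1$ in $k$, we extend $V_k$ to $G_\Q$ in this way. Then $\tau$ acts on $H(n)$, with eigenspaces $H(n)^\pm$.

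Let $M$ be the field cut out over $K_\infty$ by $T$ and $\chi$. By the second consequence and Bogomolov's theorem on homotheties \cite{Bog}, a central element of $\Gal(M/K)$ acts on $V_k$ by a scalar other than $1$.

\emph{Step 3: choice of $\lambda$.} Let $\mathbf G=\prod_jG_K$. It acts on $V_k$ through $\lim_{\mathcal U}:\mathbf G\to G_K$. Let $\mathbf G_M$ be the inverse image of $G_M$. A class in $H^1(C(n)\otimes\Lambda/P)$ is a limit of cocycles $y_j$, and it defines the cocycle $(g_j)\mapsto\lim y_j(g_j)$ of the abstract group $\mathbf G$. The resulting map $H(n)\to H^1(\mathbf G,V_k)$ is injective. For if the limit cocycle is a coboundary, then, after scaling, so are $\mathcal U$-almost all $y_j$ modulo any given power of $\mathfrak m$. The class then comes from $H^0$ of the cones of the local conditions, and these groups vanish over $k$. At $w\nmid p$ this is because the conditions contain the local $H^0$. At $w\mid p$ it is because $\alpha$ is not a root of unity. By the central scalar, restriction to $\mathbf G_M$ is still injective.

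For $h\in\mathbf G_M$ let $e(h)\in\Hom(H(n),V_k)$ be evaluation at $h$. By absolute irreducibility the $e(h)$ span this space over $k$. Chebotarev's theorem gives an ultraprime $\lambda$ whose Frobenius elements approximate $\tau h_j$ as closely as we wish. On $H(n)$ we then have
$$\fin_\lambda=e(h)+e(\tau h\tau).$$
These maps form an additive group. If $\theta^2\neq1$ in $k$, the two terms transform under non-isomorphic irreducible representations, so the group spans $\Hom(H(n),V_k)$. If $\theta^2=1$ in $k$, it spans the $\tau$-equivariant maps.

Suppose $\dim H(n)\geq2$, and that either $\theta^2\neq1$ in $k$ or both $H(n)^\pm$ are non-zero. For a suitable $y\in H(n)$ the quadratic form $a\mapsto\det(a(x),a(y))$ is non-zero on the span, hence on the group. So we can choose $\lambda$ with $\fin_\lambda$ surjective and $\fin_\lambda(x)\neq0$. By reciprocity $\sing_\lambda$ vanishes on $H(n\lambda)$, and $\dim H(n\lambda)=\dim H(n)-2$.

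In the remaining case $H(n)=H(n)^\epsilon$ for one sign $\epsilon$. Choose $\lambda$ with $\fin_\lambda(x)\neq0$. The kernel $H'$ of $\fin_\lambda$ has codimension one and is non-zero. By reciprocity $H(n\lambda)/H'$ embeds in the orthogonal complement of $\fin_\lambda(H(n))$ in the transverse subspace. This is a line of sign $-\epsilon$, since the local pairing is $\tau$-invariant. So either the dimension drops, or it stays the same and we are in the previous case. The process therefore ends with $\dim H(n)=1$.
\end{proof}

\subsection{Non-vanishing Modulo $\varpi$}
\begin{lemma}\label{cong}
Let $p\nmid M$, let $q\mid M$ be prime, and let $\eta$ be a homomorphism from $\Gamma_0(M)$ to an abelian $p$-group. If $\eta$ vanishes on a congruence subgroup and $U_q\eta=0$, then $\eta=0$.
\end{lemma}
\begin{proof}
We have $\eta=\eta_1+\eta_2$, where $\eta_1$ factors through the lower right entry modulo $M$ and $\eta_2$ factors through $\mathrm{SL}_2(\Z_p)$. Put $g_i=\left(\begin{smallmatrix}1&i\\0&q\end{smallmatrix}\right)$. Then $(U_q\eta)(\gamma)=\sum_{i=0}^{q-1}\eta(g_i\gamma g_{j(i)}^{-1})$ for a permutation $j$. This equals $q\eta_1(\gamma)+q\eta_2(g_0\gamma g_0^{-1})$, so $U_q$ is injective on such $\eta$.
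\end{proof}

Put $f^{[N]}=\sum_{(n,N)=1}a_n\bq^n$, a form of level $N^2$. An \emph{eigenclass} is a class $\xi$ on $X_0(N^2)$, with values in a one-dimensional $\F[G_\Q]$-module $W$, on which all Hecke operators act as they do on $f^{[N]}$. In particular $U_q\xi=0$ for $q\mid N$. By the $\bq$-expansion principle $\omega(\xi)$ is a multiple of $f^{[N]}$.

Let $n_\chi$ be the product of the primes $q\mid c_1$ for which the element $\rho_q$ of (\ref{rho}) is a unit. These primes satisfy $q+1=a_q=0$ in $\F$. For $n\mid n_\chi$, form $\bar\bd_n$ from $\xi$ with $m=c_0$, $\bar\cO=\F$ and the coefficients (\ref{rho}). Let $\bar\kappa_n(\xi)\in H^1(K,W\otimes\Omega(\bar\theta^{-1}))$ be its image.

\begin{proposition}\label{nonvan}
Let $\xi\neq0$ be an eigenclass. Suppose that either (a) $\omega(\xi)\neq0$, or (b) $\chi=1$. Let $\ell\nmid Npc_0n$ be an inert prime such that $F_\ell$ acts trivially on $W$. Then $\fin_\ell(\bar\kappa_n(\xi))\neq0$ in $W\otimes\Omega$. In particular $\bar\kappa_n(\xi)$ is not $\Omega$-torsion.
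\end{proposition}
\begin{proof}
Let $G_0$ be the torsion subgroup of $\mathcal G=\Gal(K[c_0np^\infty]/K)$. The group $\bigoplus_{q\neq p}K_q^\times/\Q_q^\times\cO_{c_0n,q}^\times$ embeds in $\mathcal G$. Let $G_1=\prod G_{1,q}$ be its torsion subgroup. Only the primes $q\neq p$ dividing $c_0nD_K$ contribute. Let $\mathcal R\subset\Gal(K^{ab}/K)$ represent $G_0/G_1$. It satisfies the hypothesis of Theorem \ref{CV}.

Embed $\Omega(\bar\theta^{-1})$ in $\F[[\mathcal G]]$ as the $\bar\chi$-eigenspace of $G_0$. Then $\bar\kappa_n(\xi)$ becomes the limit of $\alpha^{-k}(\xi(Z_k)-\alpha^{-1}\xi(Z_{k-1}))$, where
$$Z_k=\sum_{\sigma\in\mathcal R}\bar\chi(\sigma)^{-1}\sigma\sum_vm(v)\,x_k(v).$$
Here $v=(v_q)$ runs over the vertices of the trees of lattices in the $K_q$. The point $x_k(v)$ is the CM point whose lattice is $v_q$ at the primes in question and $\cO_{p^k}$ elsewhere. The weight is a product $m=\prod m_q$. For $q\nmid n$, the function $m_q$ is $\bar\chi^{-1}$ on the $G_{1,q}$-orbit of $\cO_{c_0,q}$. For $q\mid n$, it is $\rho'_q$ at $\cO_{K,q}$ and $i\rho_q$ at the $i$-th neighbour of this vertex.

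Adding a level structure modulo scalars at these primes gives a curve $\tilde X$ of level $M$ prime to $p\ell$, with CM points $\tilde x_k$. It has maps $\beta_v:\tilde X\to X_0(N^2)$ over $\Q$ such that $\beta_v(\tilde x_k)=x_k(v)$. Put $\xi'=\sum m(v)\beta_v^*\xi$. For a supersingular point $s$ let $\phi(s)\in W$ be the value of $\xi'(s)$ at Frobenius.

Suppose that $\fin_\ell(\bar\kappa_n(\xi))=0$. Then for every $\gamma$ the sum $\sum_\sigma\bar\chi(\sigma)^{-1}\phi(\red(\sigma\gamma\tilde x_k))$ is $\alpha^{-1}$ times the same sum for $k-1$. So it is constant as $\gamma$ runs over an open subgroup that does not depend on $k$. By Theorem \ref{CV}, $\phi$ is constant on the supersingular points of some component. Subtract a constant class and apply Theorem \ref{Ihara}(a). We find that $\xi'$, restricted to this component, becomes geometrically trivial over $X(M)$. By smooth proper base change this also holds in characteristic zero. It then holds on every component, because the components are Galois conjugate.

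In case (b), $\xi'$ is the pull-back of $\sum_dB_d^*\xi$, where $d$ runs over the square free divisors of $D_K$ prime to $p$. This class is killed by $U_q$ for $q\mid N$, so it is zero by Lemma \ref{cong}. Apply Theorem \ref{Ihara}(b) and Lemma \ref{cong} to the primes of $D_K$ one at a time. We get $\xi=0$, a contradiction.

In case (a), we get $\omega(\xi')=0$, that is, $\sum m(v)\beta_v^*f^{[N]}\equiv0\pmod\varpi$. The translate of this form by $(g_q)\in\prod\mathrm{GL}_2(\Q_q)$ has first Fourier coefficient
$$\prod_q\ \sum_{v_q}m_q(v_q)\mathcal W_q(g_qv_q),$$
where $\mathcal W_q$ is the normalized spherical Whittaker function of $f$. Identify the vertices with the discs $b+q^j\Z_q$ in $\Q_q$. Then $\mathcal W_q$ is zero for $j<0$, and for $j=0$ it is $\mathbf e_q(b)$, where $\mathbf e_q$ is an additive character with kernel $\Z_q$. We show that each factor is non-zero modulo $\varpi$ for some $g_q$, which is a contradiction.

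We claim that there are an end of the tree and two vertices $v_1,v_2$ with the following properties. They have the same neighbour in the direction of the end, $m_q(v_1)\neq m_q(v_2)$, and no vertex of the support lies on a horocycle farther from the end. To see this, take the smallest ball containing the support and centred at $\cO_{K,q}$. (If $q$ is ramified, centre it at the midpoint of the edge fixed by $K_q^\times$.)
\begin{itemize}
\item If the radius exceeds $1$, take $v_1,v_2$ on the boundary and in one orbit of the last step of the conductor filtration, on which $\bar\chi$ is non-trivial. Take an end beyond the centre.
\item If the radius is $1$, then $m_q$ is not constant on the neighbours of the centre. Take two of them with different values, and an end in a third direction.
\item If the radius is $1/2$, the support is an edge $\{v_0,v_1\}$. Take for $v_2$ another neighbour of $v_0$, and an end in a third direction.
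\end{itemize}
Now move the end to $\infty$ and $v_1,v_2$ to discs with $j=0$. The whole support then has $j\leq0$. Using diagonal matrices, we can make the factor equal to $\sum_{b\in\Q_q/\Z_q}m_q(b)\mathbf e_q(ub)$ for any $u\in\Z_q^\times$. If all these sums vanished, $m_q$ would be invariant under $q^{-1}\Z_q/\Z_q$ on this horocycle. This contradicts $m_q(v_1)\neq m_q(v_2)$.

For the last assertion, take $\ell$ whose Frobenius acts on $K$ and $W$ as complex conjugation.
\end{proof}

\subsection{Eisenstein Classes and Elliptic Units}
Call a constituent $\psi$ of $\bar T$ \emph{\'etale} if it is unramified at $p$ and $\psi(p)=\alpha$ in $\F$. We lift such a $\psi$ to a Dirichlet character modulo $N$ of order prime to $p$. The other constituent is $W_\psi=\F(1)\otimes\psi^{-1}$, and
\begin{equation}\label{eis}
f^{[N]}\equiv E_\psi:=\sum_{d,e\geq1}\psi(d)\psi^{-1}(e)\,e\,\bq^{de}\pmod\varpi.
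\end{equation}
Let $B_\psi$ be the Selmer complex of $W_\psi\otimes\Omega(\bar\theta^{-1})$ with the zero condition at the primes dividing $\fN$ and no condition at those dividing $p\bar\fN c_0$.

\begin{proposition}\label{units}
Let $\psi$ be \'etale. There is an eigenclass $\xi_\psi$ with values in $W_\psi$ such that $\omega(\xi_\psi)\neq0$, the complex $B_\psi/\bar\kappa_1(\xi_\psi)$ is torsion, and its characteristic ideal is $\Omega$.
\end{proposition}
\begin{proof}
\emph{Step 1: a modular unit.} Regard a point of $Y_0(N^2)$ as an elliptic curve $A$ with a decomposition $A[N]=\langle P\rangle\oplus\langle Q\rangle$. The point $z$ corresponds to $A=\C/(\Z+\Z Nz)$, $P=z$, $Q=1/N$. Normalize the generators so that the Weil pairing $e_N(P,Q)$ is the same as for this pair. Put $\zeta=e^{2\pi i/N}$, and define $\hat\psi:\Z/N\to\cO$ by $\psi(d)=\sum_b\hat\psi(b)\zeta^{bd}$. Put $\Phi(a,b)=\psi^{-1}(a)\hat\psi(b)$. Fix an integer $r>1$ prime to $6p$ with $r\equiv1\pmod{Nc_0}$. Writing groups of units additively and tensoring them with $L$, put
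$$U=\frac1{2(r^2-1)}\sum_{a\in(\Z/N)^\times}\ \sum_{b\in\Z/N}\Phi(a,b)\ {}_r\Theta_A(aP+bQ).$$
Replacing $(P,Q)$ by $(uP,u'Q)$ multiplies $U$ by $\psi(uu')$. So $U$ is a unit on $Y_0(N^2)$ over $\Q(\mu_N)$, on which the Galois group acts by $\psi$.

Now $(r^2-1)^{-1}{}_r\Theta_A(aP+bQ)$ is the Siegel unit $g_{a/N,b/N}(Nz)$. It is a power of $\bq$ times
$$\prod_{e\equiv a}(1-\zeta^b\bq^e)\prod_{e\equiv-a}(1-\zeta^{-b}\bq^e),$$
with $e>0$ and congruences modulo $N$ \cite[1.9]{Kato}. Since $\sum_b\hat\psi(b)=0$, we find that $U$ has value $1$ at $\infty$ and that $d\log U=-E_\psi\,d\bq/\bq$. Let $Y=Y_0(N^2)\cup\{\infty\}$. The Kummer class $\mathcal E$ of $U$ is a class on $Y$ with values in $L(1)(\psi^{-1})$. It has the Hecke eigenvalues of $E_\psi$.

This class is integral. The terms $(a,b)$ and $(-a,-b)$ are equal, so $U$ is an $\cO$-linear combination of Siegel functions. These are modular for a congruence subgroup \cite{KL}. So the period homomorphism $\Gamma_0(N^2)\to L/\cO$ of $U$ vanishes on a congruence subgroup. It is killed by $U_q$ for $q\mid N$, hence is zero by Lemma \ref{cong}.

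By (\ref{eis}) and the $\bq$-expansion principle, the residues of $d\log U$ at all cusps vanish modulo $\varpi$. Thus $\xi_\psi=\mathcal E\bmod\varpi$ extends to $X_0(N^2)$, and it is an eigenclass. Everything so far has coefficients in the maximal unramified subring of $\cO$, and the Kummer image of the units is saturated in $H^1(Y_{\bar\Q},\Z_p(1))$. So modulo $p$ we can write $U=\sum\epsilon_iU_i$, where the $\epsilon_i$ lift a basis of $\F$, and the $U_i$ are modular units with value $1$ at $\infty$ and divisor divisible by $p$. The $U_i$ are units along the fibre at $p$. Hence $\omega(\xi_\psi)$ is a non-zero multiple of $d\log U\bmod\varpi$, which is non-zero.

\emph{Step 2: values at Heegner points.} Let $\theta_0$ be $\theta$ with $\chi$ replaced by the Teichm\"uller lift of $\bar\chi$. Put $\vartheta=\psi\theta_0$ and $\vartheta_w=\vartheta(\Fr_w)$. Let $u\in H^1(K,\Lambda(1)(\vartheta^{-1}))$ be the image of $\by_{c_0}(\mathcal E)$. It reduces to $\bar\kappa_1(\xi_\psi)$. Let $z$ be the specialization to $\Lambda$ of $z_{Nc_0}$. Write $\doteq$ for equality up to $\Lambda^\times$. We claim that
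\begin{equation}\label{gamma}
u\doteq z\cdot\prod_w\frac{1-q^{-1}\vartheta_w}{1-\vartheta_w^{-1}},
\end{equation}
where $w$ runs over the primes dividing $\fN$ at which $\psi$ is unramified, and $q=\mathrm Nw$. The cohomology group has no $\varpi$-torsion, and the torsion at the finite layers is bounded. So we may compute at the finite layers after inverting $p$.

Let $m=c_0p^k$ and $A_1=\C/\fN^{-1}$. Let $P$ and $Q$ generate $A_1[\bar\fN]$ and $A_1[\fN]$. The point $x_m$ corresponds to $A_1/\langle1/m\rangle$, with the images of these two subgroups. Put
$$v_{a,b}={}_r\Theta_{A_1}\bigl(m^{-1}(aP+bQ)+1/m\bigr),$$
where the first $m^{-1}$ is taken modulo $N$. As $k$ varies these elements are norm compatible. Apply the norm compatibility of ${}_r\Theta$ to the isogenies $A_1\to A_1/\langle d/m\rangle$ and use M\"obius inversion. This gives
$$\frac12\sum_{j\in(\Z/m)^\times}\sum_{a,b}\Phi(a,b)\,{}_r\Theta_{A_1}\bigl(m^{-1}(aP+bQ)+j/m\bigr)=(r^2-1)\sum_{d\mid m}\mu(d)\psi(md)^{-1}U(x_{m/d}).$$
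Apply $\pr$ from the ray class field $K(Nm)$. On the left, the sum over $j$ is a trace over a subgroup on which $\vartheta$ is trivial. On the right, only $d=1$ and $d=p$ survive, because $\theta_0$ has conductor exactly $c_0$ away from $p$. For large $k$ we have $[K(Nm):K[m]]=\varphi(N)^2\varphi(m)/2$. We conclude that
$$(r^2-1)\,u\doteq\varphi(N)^{-2}\sum_{a,b}\Phi(a,b)\,\pr(v_{a,b}).$$

By Shimura reciprocity, the $\varphi(N)\varphi(d)$ terms in which $b$ has order $d$ are equal. They vanish unless the conductor of $\psi$ divides $d$. Let $\mathfrak d\mid\fN$ have norm $d$, and let $[d]$ be the Artin symbol of the idele equal to $d$ at the primes dividing $\fN$ and to $1$ elsewhere. Reciprocity also gives $v_{1,N/d}=\sigma_0[d]\,{}_rz_{\bar\fN\mathfrak dc_0}$, with $\sigma_0$ independent of $d$. Since $\vartheta(\sigma_{(r)})=1$, the norm relations give
$$\prod_{w\mid\fN,\ w\nmid d}(1-\vartheta_w^{-1})\cdot\pr({}_rz_{\bar\fN\mathfrak dc_0})=\frac{\varphi(N)}{\varphi(d)}\,(r^2-1)\,z.$$
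Therefore
$$u\doteq z\cdot\sum_{\mathrm{cond}(\psi)\mid d\mid N}\hat\psi(N/d)\,\vartheta([d])\prod_{w\mid\fN,\ w\nmid d}(1-\vartheta_w^{-1})^{-1}.$$
The sum is a product over the primes $q\mid N$. If $\psi$ is ramified at $q$, the local factor has one non-zero term. It is a Gauss sum of $q$-power conductor times a unit, hence a unit. If $\psi$ is unramified at $q$, the local factor is
$$\frac{1-q^{-1}}{1-\vartheta_w^{-1}}-q^{-1}\vartheta_w=\frac{1-q^{-1}\vartheta_w}{1-\vartheta_w^{-1}}.$$
This proves (\ref{gamma}).

\emph{Step 3: specialization.} Let $\mathfrak q$ be the kernel of $\Lambda_K\to\Omega$. Taking $\fa$ with $\sigma_\fa$ non-trivial in $\Gamma$, we see that $z_{Nc_0}$ is integral at $\mathfrak q$. The factors in (\ref{gamma}) are units at $(\varpi)$. So by Proposition \ref{nonvan}(a), the reduction $\bar z$ is not torsion. It follows that at $\mathfrak q$ the complex $B_K/z_{Nc_0}$ is represented by a square matrix, in degrees $1$ and $2$. By Theorem \ref{JLK} its determinant is a unit. So the complex is acyclic at $\mathfrak q$, and $(B_K\otimes\Omega)/\bar z$ is torsion with characteristic ideal $\Omega$.

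Imposing the zero condition at $w\mid\fN$ multiplies this ideal by the quotient of the characteristic ideals of the local $H^1$ and $H^2$. The quotient is trivial if $\psi$ is ramified at $w$. Otherwise it is generated by $(1-q\bar\vartheta_w^{-1})/(1-\bar\vartheta_w^{-1})$. By (\ref{gamma}), replacing $\bar z$ by $\bar u$ divides the ideal by the same factors.
\end{proof}

\subsection{The Congruence}
\begin{proposition}\label{rigid}
If $\xi$ is an eigenclass with values in a constituent $W$ of $\bar T$ and $\omega(\xi)=0$, then $\xi=0$.
\end{proposition}
\begin{proof}
The statement does not involve $\chi$, so we take $\chi=1$ in this proof. As $a_p$ is a unit, $\xi$ factors through the ordinary part of $J_0(N^2)[p]$. By Section \ref{serre} it then factors through the \'etale quotient. By the Eichler-Shimura relation, $W$ is an \'etale constituent $\psi$. As in Section \ref{heeg}, the class $\bar\kappa_1(\xi)$ is locally trivial above $p$. The local cohomology at the primes dividing $N$ is $\Omega$-torsion. So by duality the class lies in the dual of $H^2(B_\psi)\otimes\mathrm{Frac}\,\Omega$, which is zero by Proposition \ref{units}. Thus $\bar\kappa_1(\xi)$ is torsion, and $\xi=0$ by Proposition \ref{nonvan}(b).
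\end{proof}

Define $\pi_N=\sum_{d\mid N}\mu(d)a_dd^{-1}B_d^*\pi$, a class on $X_0(N^2)$. Its tangent map is $c_\pi f^{[N]}$, and it has the Hecke eigenvalues of $f^{[N]}$. By Section \ref{heeg} its Heegner class is
$$\kappa_N=\prod_{w\mid\fN}P_w\cdot\kappa.$$
Using Lemma \ref{lattice}, \emph{we now take $T$ to be the $\cO$-span of the image of $\pi_N$.}

\begin{corollary}\label{congruence}
For this lattice $c_\pi$ is a unit. There is an exact sequence $0\to\F(\psi)\to\bar T\to W_\psi\to0$ with $\psi$ \'etale, in which $\bar T^+$ maps isomorphically to $W_\psi$. The image of $\pi_N$ in $W_\psi$ is a non-zero multiple of $\xi_\psi$.
\end{corollary}
\begin{proof}
Let $W$ be a one-dimensional quotient of $\bar T$, and let $\xi$ be the image of $\pi_N$ in $W$. It is a non-zero eigenclass, so $\omega(\xi)\neq0$ by Proposition \ref{rigid}. Thus $\xi$ is non-zero on the multiplicative part, which $\pi_N$ maps into $T^+$. Hence $\bar T^+\simeq W$, and the image of the multiplicative part spans $T^+$. This means that the tangent map of $\pi_N$ is non-zero modulo $\varpi$, so $c_\pi$ is a unit. The kernel of $\bar T\to W$ is isomorphic to $\bar T^-$ at $p$, so it is an \'etale constituent $\psi$. Finally, $\omega(\xi)$ and $\omega(\xi_\psi)$ are non-zero multiples of $f^{[N]}$. Apply Proposition \ref{rigid} to the combination of $\xi$ and $\xi_\psi$ killed by $\omega$.
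\end{proof}

At a split prime $q=w\bar w$, the \emph{mixed} condition will mean the zero condition at $w$ and no condition at $\bar w$. When $q\mid N$ we take $w\mid\fN$. This condition is self-dual for our pairing and commutes with base change.

For $n\mid n_\chi$ let $\bar C(n)$ be the Selmer complex of $\bT/\varpi$ with the following conditions: the ordinary one at $p$, the mixed one at $N$, the reduction of $[T\to\mathcal L_q]\otimes\Lambda$ at $q\mid n$, and the unramified one elsewhere. It is self-dual over $\Omega$. Define $\bar\kappa_n=\bar\kappa_n(\pi_N)\in H^1(K,\bT/\varpi)$ in the same way as $\bar\kappa_n(\xi)$.

For $q\mid c_1$ put $e_q=\sum_{i=0}^q\zeta_q^{-i}\sigma_q^i$. Then $e_q=\Tr_q+(1-\zeta_q)D'_q$ with $D'_q\equiv D_q\pmod\varpi$. So (\ref{norm}) gives, for $q\nmid m$,
\begin{equation}\label{divide}
e_q\,\by_{mq}(\pi_N)=t_q\bigl(\rho_qD'_q\,\by_{mq}(\pi_N)+\rho'_q\,\by_m(\pi_N)\bigr).
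\end{equation}

\begin{proposition}\label{modp}
For every $n\mid n_\chi$ we have $\bar\kappa_n\in H^1(\bar C(n))\otimes\mathrm{Frac}\,\Omega$. The complex $\bar C(n)\sslash\bar\kappa_n$ is torsion, with characteristic ideal $\Omega$.
\end{proposition}
\begin{proof}
The class satisfies the condition at $p$ by the local form of (\ref{left}). It is unramified outside $Npc_0n$. At the primes dividing $Nc_0$ the local cohomology is torsion. Let $q\mid n$. Replace $D_q$ by $D'_q$ in the definition of $\bd_n$, which does not change its reduction. By (\ref{divide}) the new class is killed by $\sigma_q-\zeta_q$, so by (\ref{left}) it lies in $H^1(K,T\otimes e_qR_{c_0n})$. As a $G_{K_q}$-module, $T\otimes e_qR_{c_0n}$ is $T(\chi^{-1})$ tensored with a flat module with trivial action. So its local cocycles come from $\mathcal L_q$, and $\bar\kappa_n$ satisfies the condition at $q$.

Let $n=1$. Corollary \ref{congruence} gives a triangle $B'\to\bar C(1)\to B_\psi$, in which $B'$ has the zero condition at $p$. The pairing identifies $B'$ with $R\Hom(B_\psi,\Omega)[-3]$. The image $\bar u$ of $\bar\kappa_1$ is a non-zero scalar multiple of $\bar\kappa_1(\xi_\psi)$. Hence $\bar C(1)\sslash\bar\kappa_1$ is an extension of $B_\psi/\bar u$ by $R\Hom(B_\psi/\bar u,\Omega)[-3]$. By Proposition \ref{units} it is torsion, with characteristic ideal $\ch(B_\psi/\bar u)^2=\Omega$.

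Now suppose that the assertion holds for $n$, and let $q\mid n_\chi/n$. By (\ref{CH}), $F_q$ acts trivially on $\bar T$. Since $\rho_q$ is a unit, $\sing_q$ maps $\mathcal L_q/\varpi$ isomorphically onto $\bar T$. So $\mathcal L_q/\varpi$ is a Lagrangian complement of the unramified subspace. By Proposition \ref{nonvan}(a) with $\ell=q$, the element $\fin_q(\bar\kappa_n)$ has non-zero image in $W_\psi\otimes\Omega$. By Lemma \ref{koly},
$$\sing_q(\bar\kappa_{nq})=-\rho_q\Fr_q\,\fin_q(\bar\kappa_n).$$
After clearing a common denominator, Lemma \ref{switch} over $\Omega$ gives the assertion for $nq$.
\end{proof}

\subsection{End of the Proofs}
\begin{proof}[Proof of Theorem \ref{main}]
Let $C'$ be obtained from $C$ by taking the mixed condition at the primes dividing $Nc_2$. The two complexes agree at $(\varpi)$. Put $t=\prod_{q\mid c_1}t_q$, a generator of $\ft_\chi$. By (\ref{euler}), passing from $C$ to $C'$ contributes the factor $\prod_{w\mid\fN}P_w^2$. Passing from $\kappa$ to $\kappa_N$ removes it. Since $c_\pi$ is a unit, we have
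$$\Delta=\ch(C'\sslash t^{-1}\kappa_N)^{-1},$$
provided that this complex is torsion.

Let $G_0$ be the torsion subgroup of $\Gal(K[cp^\infty]/K)$, and put $e_\chi=\sum_{\sigma\in G_0}\chi(\sigma)^{-1}\sigma$. By (\ref{left}), $H^1(K,\bT)$ is the $\chi$-eigenspace of $G_0$ in $H^1(K,T\otimes R_c)$, a group without $\varpi$-torsion. The class $\kappa_N$ corresponds to $e_\chi\by_c(\pi_N)$. The element $e_\chi$ has the factor $e_q$ for each $q\mid c_1$. So $t^{-1}\kappa_N$ is integral by (\ref{divide}). We compute its reduction, and that of $C'$, one prime at a time.
\begin{itemize}
\item Let $q\mid n_\chi$. Then (\ref{divide}) reduces to the operator that defines $\bar\kappa_{n_\chi}$, and the local condition reduces to that of $\bar C(n_\chi)$.
\item Let $q\mid c_1/n_\chi$. Then $\rho_q\equiv0$ and $\rho'_q$ is a unit, so (\ref{divide}) removes $q$ from the conductor. The local condition reduces to the unramified one.
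\item Let $q=w\bar w\mid c_2$. The factor of $e_\chi$ at $q$ reduces to the trace. By (\ref{norm}) it removes $q$ from the conductor and multiplies the class by $a_q-\bar\theta(\Fr_w)-\bar\theta(\Fr_w)^{-1}$. Since $q\equiv1\pmod p$, this element generates the characteristic ideals of both $H^1(K_w,\bT/\varpi)$ and $H^2(K_{\bar w},\bT/\varpi)$. So it exactly compensates for the change from the unramified condition to the mixed one.
\end{itemize}
It follows from Proposition \ref{modp} that $C'\sslash t^{-1}\kappa_N$ is acyclic at $(\varpi)$, and that its reduction has characteristic ideal $\Omega$. In particular $C\sslash\kappa$ is torsion, which gives the statement on ranks. A generator $\delta$ of $\Delta$ is a unit at $(\varpi)$, and its reduction is a unit of $\Omega$. By Proposition \ref{ES} we have $\delta\in\Lambda[1/p]$, hence $\delta\in\Lambda$. So $\delta\in\Lambda^\times$.
\end{proof}

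\begin{proof}[Proof of Theorem \ref{equiv}]
The assertion is that $C_R\sslash\by$ is torsion and that $c_\pi^2\,\ch(C_R\sslash\by)=R$. By Lemma \ref{lattice} we may use the lattice of Corollary \ref{congruence}, for which $c_\pi$ is a unit. The ring $R$ is Cohen-Macaulay, so it is enough to check the equality at the height one primes.

For large $\cO$, the ring $R[1/p]$ is a product of copies of $\Lambda[1/p]$, given by characters $\chi$ of $p$-power conductor. So Theorem \ref{main} shows that the complex is torsion, and it settles the primes not containing $p$. A height one prime containing $p$ is the kernel of $\bar\theta:R\to\Omega$ for such a $\chi$. At that prime $\by$ is a unit multiple of $\by_1(\pi_N)$, and the local complexes at $N$ are acyclic. By Proposition \ref{modp} with $n=1$ and Nakayama's lemma, $C_R\sslash\by$ is acyclic there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conv}]
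Let $P$ be the augmentation ideal of $\Lambda$. Since $\alpha$ is not a root of unity, $H^1(C\otimes\Lambda_P/P)=H^1_f(K,V(\chi^{-1}))$. If this space has dimension one, then $C_P\simeq\Lambda_P[-1]\oplus\Lambda_P[-2]$, so $X_P$ has no torsion. By Theorem \ref{main}, $\kappa$ generates $S_P$. Its image in $H^1(K,V(\chi^{-1}))$ is therefore non-zero. By the norm relations this image is a multiple of the $\chi$-component of the Heegner point of conductor $cp^s$, which is thus non-torsion. The Gross-Zagier formula of \cite{YZZ} completes the proof.
\end{proof}

\end{document}
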